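\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\sO}{\mathsf O}
\newcommand{\ls}{\lambda^\sharp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Nonexistence of $BV$ entropy solutions for Euler flows]
{Nonexistence of $BV$ entropy solutions for steady supersonic and one-dimensional Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $BV$ data with large jumps, the Glimm scheme gives a local entropy solution when the Riemann solutions at these jumps satisfy the stability condition of Schochet. In this paper, we show that local existence can fail without this condition, already for the full Euler equations of a polytropic gas. For two-dimensional steady supersonic flows, with any adiabatic exponent $\gamma>1$, there is an open set of incoming flows in $BV$ whose generic element has no supersonic entropy solution of bounded variation, however short the distance. The same holds for one-dimensional unsteady flows away from the vacuum when $\gamma<1+(33+24\sqrt2)^{-1}$, which is exactly the range where a pattern of two shocks and a contact discontinuity can violate the condition. We first amplify linear waves between the two shocks by slightly bending the shock-fronts. We then construct exact piecewise smooth solutions with arbitrarily large total variation from arbitrarily small perturbations of the Riemann data, and prove that they are unique. The nonexistence follows by a category argument.
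\end{abstract}
\maketitle

\section{Introduction}

Consider a hyperbolic system of conservation laws in one space variable,
\begin{equation}\label{sys}
W(U)_t+H(U)_y=0,
\end{equation}
with initial data $U_0$ of bounded variation. When the total variation is small, global entropy solutions were constructed by Glimm \cite{G}, and their $L^1$ stability is well understood; see \cite{BLY,BB,Da}. When it is large, even local existence is delicate. At the large jumps of $U_0$, the Riemann solutions contain strong waves, and weak waves may be reflected among these infinitely often in an arbitrarily short time. Schochet \cite{Sch} proved local existence in $BV$ under a linearized condition on these Riemann solutions: the matrix formed by the absolute values of the reflection and transmission coefficients has spectral radius less than one. The corresponding well-posedness theory was developed by Lewicka-Trivisa \cite{LT} and Lewicka \cite{Le}. The condition is not automatic in gas dynamics, where it can fail for $\gamma$ close to $1$.

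Whether solutions exist when the condition fails cannot be read off from the linearized problem, since taking absolute values ignores all cancellations. For the Euler equations, the linearized waves in fact lose energy at each reflection from a shock. Blowup of the total variation was exhibited by Jenssen \cite{J}, Baiti-Jenssen \cite{BJ}, and Young-Szeliga \cite{YS} for specially designed $3\times3$ systems, and by Bressan-Chen-Zhang \cite{BCZ} for approximate solutions of the $p$-system. We refer to Bressan \cite{Br} for the open questions on large data. To our knowledge, it has not been known whether the Euler equations admit a local $BV$ solution for all $BV$ data whose Riemann problems are solvable away from the vacuum.

In this paper, we give a negative answer for two physical systems. The first governs one-dimensional unsteady flows, with $U=(\rho,v,p)$:
\begin{equation}\label{uns}
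\left\{\begin{array}{l}
\rho_t+(\rho v)_y=0,\\
(\rho v)_t+(\rho v^2+p)_y=0,\\
\big(\rho(\frac12v^2+e)\big)_t+\big(\rho v(\frac12v^2+e)+pv\big)_y=0.
\end{array}\right.
\end{equation}
The second governs two-dimensional steady flows, with $U=(\rho,u,v,p)$ and with $t$ now denoting the coordinate in the flow direction:
\begin{equation}\label{ste}
\left\{\begin{array}{l}
(\rho u)_t+(\rho v)_y=0,\\
(\rho u^2+p)_t+(\rho uv)_y=0,\\
(\rho uv)_t+(\rho v^2+p)_y=0,\\
(\rho uB)_t+(\rho vB)_y=0.
\end{array}\right.
\end{equation}
Here $\rho$ is the density, $p$ the pressure, and $v$ or $(u,v)$ the velocity. The gas is polytropic with $\gamma>1$, so that the temperature, internal energy, entropy, and sonic speed are
$$
\theta=\frac p\rho,\qquad e=\frac{\theta}{\gamma-1},\qquad S=\frac{\ln(p\rho^{-\gamma})}{\gamma-1},\qquad c=\sqrt{\gamma\theta}.
$$
In \eqref{ste}, we write $q=\sqrt{u^2+v^2}$, $M=q/c$, and $B=\frac12q^2+\gamma e$. The state space is $\cO=\{\rho,p>0\}$ for \eqref{uns} and $\cO=\{\rho,p>0,\ u>c\}$ for \eqref{ste}, where the systems are hyperbolic in $t$. In formulas common to both systems, we put $u=1$ for \eqref{uns}.

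We study the data near a Riemann solution made of a shock, a contact discontinuity, and a second shock. For such a pattern, Schochet's condition reads $\cI<1$, where $\cI$ is the index defined in \eqref{index} below. We prove the following.

\begin{enumerate}
\item[(i)] Whenever $\cI>1$, smooth perturbations of the Riemann data with arbitrarily small total variation produce piecewise smooth entropy solutions with arbitrarily large total variation in an arbitrarily short time (Theorem \ref{inflation}).
\item[(ii)] For \eqref{ste} with any $\gamma>1$, there is a nonempty open subset of $BV$ in which the generic initial datum has no $BV$ entropy solution with values in a compact subset of $\cO$, even locally near the origin. The datum may be taken smooth except for one jump, and of arbitrarily small total variation, close to a sonic state (Theorem \ref{main} and Corollary \ref{final}).
\item[(iii)] The generic nonexistence also holds for \eqref{uns}, near every pattern with $\cI>1$. Such patterns exist if and only if
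\begin{equation}\label{gstar}
\gamma<\gamma_*:=1+\frac1{33+24\sqrt2}=1.0149\ldots.
\end{equation}
\end{enumerate}

For steady flows, the $BV$ stability of this pattern was asserted by Chen-Rigby \cite{CR} without a condition on $\cI$, by means of a Glimm functional and the fact that each single reflection coefficient is less than one. Our results show that the uniform $BV$ bound behind this assertion is not valid for all patterns, so that a restriction such as $\cI<1$ has to be added (Remark \ref{rCR}).

The main difficulty is to destroy the cancellations in an exact solution at a small cost in total variation. We displace the shock-fronts by $O(\delta)$ and send in a train of narrow pulses of height $\delta^2$ and spacing $\delta$. The pulses which follow different paths then arrive at different times, so that their variations add up. Each pulse leaves a trace in the entropy, which is frozen in the gas, and these traces accumulate when the process is repeated on many scales. That variable delays may destroy cancellations was discovered by Coron-Nguyen \cite{CN} for the $C^1$ stability of boundary feedbacks. To dispose of the remaining waves, we weight the norm so that a reflection at a strong shock is a contraction, as was done in $L^1$ in \cite{LT} and, for the flow past a wedge, in Chen-Li \cite{CL}. The exact solutions are obtained by exchanging the roles of time and space, a device from control theory (cf. Li-Rao \cite{LR}). Their uniqueness is proved by the relative entropy method (cf. \cite{Da,Di,CFL}) with the shifts of Leger-Vasseur \cite{LV}; see Krupa \cite{Kr} for piecewise smooth solutions with one shock.

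The rest of the paper is arranged as follows. In Section 2, we write both systems in a common Lagrangian form and determine when $\cI>1$ occurs. Section 3 contains the amplification of linear waves, and Section 4 the construction of exact solutions. In Section 5, we prove their uniqueness. In Section 6, we deduce the nonexistence theorem.

\section{Euler Equations and Two-Shock Patterns}

We write either system in the form \eqref{sys}.

\begin{definition}[Entropy Solutions]\label{def}
A measurable function $U$, with values in a compact subset of $\cO$, is an entropy solution in $(0,T)\times(-\ell,\ell)$ with data $U_0$ if, for all nonnegative $\varphi\in C_c^1([0,T)\times(-\ell,\ell))$,
\begin{align*}
&\iint\big(W(U)\varphi_t+H(U)\varphi_y\big)\,dydt+\int W(U_0)\varphi(0,y)\,dy=0,\\
&\iint\big(\rho uS\varphi_t+\rho vS\varphi_y\big)\,dydt+\int(\rho uS)(U_0)\varphi(0,y)\,dy\le0.
\end{align*}
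\end{definition}

\subsection{Lagrangian coordinates}
Define $m$ by $m_y=\rho u$, $m_t=-\rho v$, and $m(0,0)=0$. The map $(t,y)\mapsto(t,m)$ is bi-Lipschitz and increasing in $y$, so it preserves the total variation at each $t$. By Wagner \cite{W}, a weak equation or inequality for $(\rho uf)_t+(\rho vf+g)_y$ is equivalent to the same one for $f_t+g_m$. Set
$$
\tau=\frac1{\rho u},\qquad w=\frac vu,\qquad \Theta=\frac\theta u,\qquad
E=\begin{cases}\frac12v^2+e&\text{for \eqref{uns}},\\ -u-p\tau&\text{for \eqref{ste}}.\end{cases}
$$
Then entropy solutions of both systems satisfy
\begin{equation}\label{lag}
\tau_t-w_m=0,\qquad v_t+p_m=0,\qquad E_t+(pw)_m=0,\qquad S_t\ge0.
\end{equation}
For \eqref{ste}, we also have $B_t=0$. Until Section 6, we only consider data for which $B$ is constant on each side of $m=0$, and we regard $B$ as a parameter.

We use $z=(p,w)$ and $S$ as coordinates of the state. The function $G=E+p\tau-wv$ equals $\gamma e-w^2/2$ for \eqref{uns} and $-q\sqrt{1+w^2}$ for \eqref{ste}, and
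\begin{equation}\label{gibbs}
dG=\tau\,dp-v\,dw+\Theta\,dS,\qquad G_{SS}>0.
\end{equation}
Smooth solutions therefore satisfy
\begin{equation}\label{smooth}
A(z,S)z_t+Jz_m=0,\quad S_t=0,\qquad A=-D_z^2G,\quad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
For \eqref{uns}, $A={\rm diag}((\rho c)^{-2},1)$. For \eqref{ste},
$$
A_{11}=\frac{(M^2-1)\sqrt{1+w^2}}{\rho^2q^3},\qquad A_{22}=\frac{q}{(1+w^2)^{3/2}},\qquad \det A=\frac{M^2-1-w^2}{\rho^2q^2(1+w^2)}.
$$
Thus $A$ is positive definite in $\cO$. The characteristic speeds are $-\lambda^-<0<\lambda^+$, where $1/\lambda^\pm=\sqrt{A_{11}A_{22}}\pm A_{12}$, and
$$
Jr^\pm=\pm\lambda^\pm Ar^\pm,\qquad r^\pm=(Z^{1/2},\pm Z^{-1/2}),\qquad Z=\sqrt{A_{22}/A_{11}}.
$$
The impedance $Z$ is $\rho c$ for \eqref{uns} and $\rho u^2/\sqrt{M^2-1}$ for \eqref{ste}.

\subsection{Shock curves}
Consider a discontinuity of \eqref{lag} with speed $s>0$ and right state $V\in\cO$, and put $\xi=1/s$. The gas crosses it from right to left. Let $\mu$ be the inverse square of the normal Mach number of $V$ relative to the discontinuity. For \eqref{uns}, $\mu=(\rho c\xi)^2$, and we set $\mu_0=0$. For \eqref{ste}, let $\zeta$ be the ratio of the tangential velocity, oriented towards increasing $t$, to the normal velocity. Then, with all quantities evaluated at $V$,
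$$
\xi=\frac{u\zeta-v}{\rho q^2},\qquad \mu=\mu_0(1+\zeta^2),\qquad \mu_0=M^{-2}.
$$

We recall the classical shock relations (cf. \cite{CF}). The left state is either $V$ or the state $\cH(V,s)$ with the same tangential velocity, whose density and pressure are those of $V$ multiplied by
$$
\frac{\gamma+1}{\gamma-1+2\mu}\qquad\text{and}\qquad\frac{2\gamma-(\gamma-1)\mu}{(\gamma+1)\mu},
$$
respectively. The entropy jump $\Sigma=S(\cH(V,s))-S(V)$ vanishes at $\mu=1$, and
\begin{equation}\label{dS}
\frac{d\Sigma}{d\mu}=-\frac{2\gamma(1-\mu)^2}{\mu\,(2\gamma-(\gamma-1)\mu)(\gamma-1+2\mu)}.
\end{equation}
A nontrivial jump thus satisfies the entropy inequality if and only if $\mu<1$. In this case the normal velocity behind it is subsonic, and
\begin{equation}\label{lax}
\lambda^+(V)<s<\lambda^+(\cH(V,s))\qquad\text{if }\cH(V,s)\in\cO.
\end{equation}

For \eqref{ste}, $\cH(V,s)\in\cO$ forces $\zeta>0$, since otherwise $u$ behind the shock would not exceed the normal velocity, which is less than $c$. The flow behind the shock is supersonic if and only if
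\begin{equation}\label{sup}
\zeta^2>\frac{(1-\mu)(\gamma-1+2\mu)}{\gamma+1}.
\end{equation}
Let $I(V)$ be the set of $\xi$ with $\mu<1$ such that $\xi>0$ in the case of \eqref{uns}, and such that $\zeta>0$ and \eqref{sup} hold in the case of \eqref{ste}. The temperature behind the shock decreases with $\mu$. Hence $I(V)$ is an open interval with right endpoint $1/\lambda^+(V)$. It contains $1/s$ for every admissible shock with $\cH(V,s)\in\cO$.

For such a shock, let a dot denote the derivative along the curve $s\mapsto\cH(V,s)$, and define the reflection coefficient $K$ by
$$
k=Z(\cH(V,s))\,\frac{\dot w}{\dot p},\qquad K=\frac{1-k}{1+k}.
$$
Then $\dot z$ is parallel to $r^++Kr^-$.

\begin{lemma}\label{shock}
For every admissible shock with both states in $\cO$, we have $\dot S\ne0$ and $|K|<1$. Moreover:
\begin{enumerate}
\item[(i)] For \eqref{uns},
\begin{equation}\label{kuns}
k^2=\frac{(1+\mu)^2}{4}\,\frac{2\gamma-(\gamma-1)\mu}{\gamma-1+2\mu},\qquad k>\frac12.
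\end{equation}
\item[(ii)] For \eqref{ste}, $K\to-1$ when the Mach number behind the shock tends to $1$ and the one ahead is fixed.
\item[(iii)] $d^2\Sigma/d\xi^2>0$ on $I(V)$, provided that $M(V)<\sqrt2$ in the case of \eqref{ste}.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality $\dot S\neq0$ follows from \eqref{dS}. For \eqref{uns}, the jumps are $[p]=\frac{2\tau}{\gamma+1}(s^2-\rho^2c^2)$ and $[w]=[p]/s$, with $\tau,\rho,c$ taken at $V$. Hence $\dot w/\dot p=(1+\mu)/(2s)$. The ratio $s/Z$ is the Mach number behind the shock, whose square is $(\gamma-1+2\mu)/(2\gamma-(\gamma-1)\mu)<1$. This gives (i) and $|K|<1$.

For \eqref{ste}, the deflection angle $\vartheta$ satisfies
$$
\tan\vartheta=\frac{\Pi\zeta}{1-\Pi},\qquad \Pi=\frac{[p]}{(\rho q^2)(V)}=\frac{2(1-\mu)}{(\gamma+1)(1+\zeta^2)}.
$$
The function $\Pi$ has a negative derivative in $\zeta$, and
$$
\frac{d}{d\zeta}\ln\tan\vartheta=\frac1\zeta-\frac{2\zeta}{(1+\zeta^2)(1-\mu)(1-\Pi)}.
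$$
This is negative exactly when $(1+\mu)\zeta^2$ exceeds the right-hand side of \eqref{sup}. So $d\vartheta/dp>0$ on $I(V)$ and also at its sonic endpoint. Since $k=\rho q^2(M^2-1)^{-1/2}d\vartheta/dp$ with the values behind the shock, we obtain $|K|<1$ and (ii).

For (iii), $\mu$ increases with $\xi$, and $-d\Sigma/d\xi$ is a positive multiple of $-\sqrt{\mu-\mu_0}\,d\Sigma/d\mu$. By \eqref{dS}, its logarithmic derivative in $\mu$ is
$$
D=\frac1{2(\mu-\mu_0)}-\frac1\mu-\frac2{1-\mu}+\frac{\gamma-1}{2\gamma-(\gamma-1)\mu}-\frac2{\gamma-1+2\mu}.
$$
We need $D<0$. The fourth term is less than $1/(2-\mu)$, which settles the case $\mu_0=0$. For \eqref{ste}, the first term equals $(1+\zeta^{-2})/(2\mu)$, and $\zeta^2>\mu(1-\mu)$ by \eqref{sup}. Therefore,
$$
D<-\frac{4\mu^2-1}{2\mu^2(1-\mu)}+\frac{3\mu-2}{2\mu(2-\mu)}.
$$
This is negative for $\mu>\mu_0>1/2$, because $4\mu^2-1>\max(0,3\mu-2)$ and $\mu(1-\mu)<2-\mu$.
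\end{proof}

\subsection{Two-shock patterns}
A \emph{two-shock pattern} is a self-similar solution with four states $U_1^0,U_1^*,U_2^*,U_2^0\in\cO$, from left to right, separated by an admissible shock, a contact discontinuity on $m=0$, and an admissible shock.

System \eqref{lag} is invariant under $(m,w,v)\mapsto(-m,-w,-v)$. We always apply this reflection to the left side $j=1$. Then each side $j=1,2$ lies in $m\ge0$, its shock has speed $\sigma_j>0$, and $U_j^*=\cH(U_j^0,\sigma_j)$. The contact conditions become
\begin{equation}\label{contact}
p_1=p_2,\qquad w_1=-w_2\qquad\text{on }m=0.
\end{equation}
Let $K_j$ be the reflection coefficients of the shocks, and let $Z_j,\lambda_j^\pm,r_j^\pm$ be evaluated at $U_j^*$. The solutions of the first equation in \eqref{smooth}, with $A$ frozen at $U_j^*$, are
\begin{equation}\label{zlin}
z_j^{\rm lin}=z_j^*+a_j(t-m/\lambda_j^+)\,r_j^++b_j(t+m/\lambda_j^-)\,r_j^-.
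\end{equation}
They satisfy \eqref{contact} if and only if $a=\sO b$, where $\sO$ is the orthogonal matrix
$$
\sO=\frac1{Z_1+Z_2}\begin{pmatrix}Z_2-Z_1&2\sqrt{Z_1Z_2}\\2\sqrt{Z_1Z_2}&Z_1-Z_2\end{pmatrix}.
$$
The \emph{index} of the pattern is
\begin{equation}\label{index}
\cI=\text{the spectral radius of }\big(|K_i\sO_{ij}|\big)_{i,j=1,2}.
\end{equation}
We denote by $\cP$ the set of pairs of outer states (in the unreflected variables) of the patterns with $\cI>1$, where, in the case of \eqref{ste}, we also require $M(U_j^0)<\sqrt2$ for $j=1,2$.

\begin{lemma}\label{patterns}
The set $\cP$ is open. For \eqref{uns}, it is nonempty if and only if $\gamma<\gamma_*$. For \eqref{ste} and any $\gamma>1$, patterns with $\cI>1$ exist for every upstream Mach number greater than $1$, and $\cP$ contains pairs arbitrarily close to a common sonic state.
\end{lemma}

\begin{proof}
In the unreflected $(p,w)$-plane, the two shock curves have slopes $-k_1/Z_1<0<k_2/Z_2$. Their intersection is transversal, so that $\cP$ is open.

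We always have $\cI\le\sqrt2\max_j|K_j|$. If $Z_2/Z_1=3+2\sqrt2$, all the entries of $\sO$ have modulus $1/\sqrt2$, and
\begin{equation}\label{best}
\cI=(|K_1|+|K_2|)/\sqrt2.
\end{equation}

For \eqref{uns}, the ratio $Z_2/Z_1$ and the two values of $\mu\in(0,1)$ can be prescribed freely. Since $k>1/2$, we have $|K|>1/\sqrt2$ if and only if $k>3+2\sqrt2$. As $\mu\to0$, $k^2$ tends to $\gamma/(2(\gamma-1))$, which equals $(3+2\sqrt2)^2$ at $\gamma=\gamma_*$. Thus $\cP\neq\emptyset$ for $\gamma<\gamma_*$. On the other hand, \eqref{kuns} decreases in $\gamma$, and at $\gamma=\gamma_*$ it is less than $\gamma/(2(\gamma-1))$ because $(1+\mu)^2(\gamma-1)<\gamma-1+2\mu$. Hence $\cI<1$ for all patterns when $\gamma\ge\gamma_*$.

For \eqref{ste}, fix $p$, $B$, and an upstream Mach number $M^0>1$. Take two oblique shocks with downstream Mach numbers $M_j\in(1,M^0)$. Scale and rotate them so that the downstream states have pressure $p$, Bernoulli constant $B$, and $v=0$. The velocity jump is normal to the shock, so $u_j^0>u_j^*>c_j^*>c_j^0$, and we obtain a pattern with $Z_j=\gamma pM_j^2/\sqrt{M_j^2-1}$. Let $M_1,M_2\to1$ with $Z_2/Z_1=3+2\sqrt2$. Then $\cI\to\sqrt2$ by \eqref{best} and Lemma \ref{shock}(ii). If $M^0$ is close to $1$, all four states are close to the sonic state with the given $p$, $B$, and $v=0$.
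\end{proof}

\section{Linear waves between the strong shocks}

Fix a pattern with $\cI>1$. A wave which leaves the contact discontinuity at time $s$ on side $j$ returns, after reflection at the straight shock, at time $\Lambda_js$, where
$$
\Lambda_j=\frac{1+\sigma_j/\lambda_j^-}{1-\sigma_j/\lambda_j^+}>1.
$$
We perturb the return times to
$$
T_j(s)=\Lambda_js+\delta d_j(s),\qquad d_j\in C_c^\infty(0,\infty).
$$
The linearized shock condition is then $b_j\circ T_j=K_ja_j$. Any defect in it will have to be supplied by the incoming flow. The next lemma gives waves which are much larger than their defect.

\begin{lemma}\label{linear}
For every $L>1$, there exist $d_1,d_2\in C_c^\infty(0,\infty)$ with $\int|d_j''|\le1$, and constants $R$ and $C$, such that the following holds for all small $\delta>0$. There are $a,b\in C_c^\infty((\frac12,R);\R^2)$ with $a=\sO b$ and
\begin{align}
&\|b\|_{C^k}\le C\delta^{2-k},\qquad k=0,1,2,\label{l1}\\
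&\sum_jTV(a_j)\ge L\delta,\qquad\sum_jTV(b_j\circ T_j-K_ja_j)\le7\delta.\label{l2}
\end{align}
\end{lemma}

\begin{proof}
Write $\|b\|=\sum_jTV(b_j)$ and $(\cT b)_j=K_j(\sO b)_j\circ T_j^{-1}$. Both $\sO=\sO^{-1}$ and $\cT$ have norm at most $\sqrt2$. We divide the proof into three steps.

\smallskip
\emph{Step 1 (Choice of the delays).} Choose $n$ with $\cI^n\ge3L$. Some column of the $n$th power of the matrix in \eqref{index}, say the $i$th, has sum at least $\cI^n$. For a word $\omega=(\omega_1,\dots,\omega_l)$ in the letters $1,2$, possibly empty, put $\omega_0=i$ and
$$
c_\omega=\prod_{k=1}^lK_{\omega_k}\sO_{\omega_k\omega_{k-1}},\qquad
\Lambda_\omega=\prod_{k=1}^l\Lambda_{\omega_k},\qquad
T_\omega=T_{\omega_l}\circ\dots\circ T_{\omega_1}.
$$
Then the sum of $|c_\omega|$ over the words of length $n$ is at least $3L$.

Let $R_0=\max_j\Lambda_j^n$, and let $\Omega$ be the finite set of words with $\Lambda_\omega\le R_0$. The values $\Lambda_\omega$ form a locally finite set. We can thus fix $\epsilon\in(0,\frac14)$ so that the intervals $\Lambda_\omega[1-2\epsilon,1+2\epsilon]$, $\omega\in\Omega$, are disjoint for distinct values of $\Lambda_\omega$, and lie to the left of the corresponding intervals for $\omega\notin\Omega$. We take each $d_j$ constant on each of the former intervals.

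Denote by $\omega|k$ the first $k$ letters of $\omega$. For $|t-1|\le\epsilon$ and small $\delta$, induction on the length gives $|T_\omega(t)/\Lambda_\omega-t|\le C\delta$ uniformly over all words, and
\begin{equation}\label{affine}
T_\omega(t)=\Lambda_\omega(t+\delta\alpha_\omega),\qquad
\alpha_\omega=\sum_{k=1}^l\frac{d_{\omega_k}(\Lambda_{\omega|k-1})}{\Lambda_{\omega|k}}\qquad\text{for }\omega\in\Omega.
\end{equation}
Suppose that $\omega\ne\omega'$ in $\Omega$ and $\Lambda_\omega=\Lambda_{\omega'}$. Neither word is a prefix of the other, so they first differ at some position $k$. The constant $d_{\omega_k}(\Lambda_{\omega|k-1})$ occurs in $\alpha_\omega$ but not in $\alpha_{\omega'}$, since $\Lambda_{\omega'|k'}$ strictly increases with $k'$. For a generic choice of the constants, $\alpha_\omega\neq\alpha_{\omega'}$ for all such pairs. Multiplying $d_1,d_2$ by a small factor, we also obtain $|\alpha_\omega|<\frac14$ and $\int|d_j''|\le1$.

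\smallskip
\emph{Step 2 (Amplification).} Let $\epsilon'\in(0,\frac12)$ be smaller than all these differences $|\alpha_\omega-\alpha_{\omega'}|$. Choose a smooth $1$-periodic function $f$ supported in $\mathbb Z+[0,\epsilon']$, and a smooth $\chi\ge0$ supported in $[1-\epsilon,1+\epsilon]$, with $\int\chi=\int_0^1|f'|=1$. Set
$$
F(t)=\delta^2\chi(t)f(t/\delta),\qquad\text{so that}\qquad TV(F)=\delta+O(\delta^2).
$$
With $e_1,e_2$ the standard basis of $\R^2$, the locally finite sum
$$
\hat b=\sum_{l\ge0}\cT^l(Fe_i)=\sum_\omega c_\omega\,(F\circ T_\omega^{-1})\,e_{\omega_l}
$$
solves $\hat b-\cT\hat b=Fe_i$ and satisfies \eqref{l1} on bounded intervals. By Step 1, the terms with $\omega\in\Omega$ have pairwise disjoint supports, which do not meet those of the other terms. Hence the variation of $\hat b$ on $(0,2R_0)$ is at least $3L\,TV(F)\ge\frac32L\delta$.

\smallskip
\emph{Step 3 (Decay and truncation).} Since $|K_j|<1$, there is $\beta>0$ with $K_j^2\Lambda_j^\beta<1$ for $j=1,2$. Put $\|b\|_\beta^2=\int_0^\infty t^{1+\beta}|b'|^2dt$. A change of variables gives
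$$
\|\cT b\|_\beta^2=\sum_jK_j^2\int\frac{T_j(t)^{1+\beta}}{T_j'(t)}\,|(\sO b)_j'|^2dt
\le(1+C\delta)\max_j\big(K_j^2\Lambda_j^\beta\big)\|b\|_\beta^2,
$$
because $\sO$ is orthogonal. For small $\delta$, it follows that $\|\hat b\|_\beta\le C\|Fe_i\|_\beta\le C\delta$. By the Cauchy-Schwarz inequality, we can fix $R_1>2R_0$, independent of $\delta$, so that $\sum_j\int_{R_1}^\infty|\hat b_j'|\le\delta$.

Let $\chi_1$ be a smooth cutoff which equals $1$ for $t\le R_1$ and $0$ for $t\ge2R_1$. Define $b=\chi_1\hat b$, $a=\sO b$, and $R=3R_1$. Then \eqref{l1} holds, $\|a\|\ge\|b\|/\sqrt2\ge L\delta$, and $\|\hat b-b\|\le\delta+O(\delta^2)$. Finally,
$$
\|b-\cT b\|\le TV(F)+(1+\sqrt2)\|\hat b-b\|\le7\delta,
$$
which is the second inequality in \eqref{l2}.
\end{proof}

\section{Piecewise smooth solutions and growth of the total variation}

We now turn the linear waves into exact solutions. Fix numbers $\ls_j$ with
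$$
\lambda^+(U_j^0)<\ls_j<\sigma_j.
$$

\begin{definition}\label{pert}
An $\varepsilon$-perturbation of the pattern consists, for $j=1,2$, of a smooth curve $m=\phi_j(t)$ with $\phi_j(0)=0$ and $\phi_j'>\ls_j$, a smooth solution $\bar U_j$ of \eqref{smooth} in $\{0\le m\le\phi_j(t)\}$, and a smooth solution $V_j$ in $\{0\le\ls_jt\le m\}$, such that:
\begin{enumerate}
\item[(i)] $\phi_j'$, $\bar U_j$, and $V_j$ stay within $\varepsilon$ of $\sigma_j$, $U_j^*$, and $U_j^0$, respectively, and are equal to them near the origin;
\item[(ii)] \eqref{contact} holds, and $\bar U_j=\cH(V_j,\phi_j')$ on $m=\phi_j(t)$.
\end{enumerate}
\end{definition}

For small $\varepsilon$, the function $\bar U$ equal to $\bar U_j$ behind the shocks and to $V_j$ ahead of them is an entropy solution.

\begin{proposition}\label{construct}
Suppose that $\cI>1$. For any $N>1$ and $\varepsilon,r>0$, there is an $\varepsilon$-perturbation such that $V_j(0,\cdot)-U_j^0$ is compactly supported in $(0,r)$ and
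$$
\sum_jTV\big(V_j(0,\cdot)\big)\le\frac1N,\qquad
TV\big(S(\bar U(t,\cdot));(-r,r)\big)\ge N\quad\text{for all }t\ge r.
$$
\end{proposition}

\begin{proof}
Take $d_j,a,b$ from Lemma \ref{linear}, with $L$ to be chosen at the end. We work on one side and drop the index $j$. The constant $C_0$ depends only on the pattern. The constants $C$ may also depend on $L$ and $\ls$, but not on $\delta$ or on the integer $P$ below.

\smallskip
\emph{Step 1 (The shock-front and the entropy).} Define a curve $m=\Phi(t)$, with parameter $s>0$, by
$$
t-m/\lambda^+=s,\qquad t+m/\lambda^-=T(s).
$$
Then $\Phi-\sigma t$ is supported in a fixed compact subset of $(0,\infty)$ and is $O(\delta)$ in $C^3$. Since $\Phi'$ is a fixed smooth function of $T'(s)$, we also have $TV(\Phi')\le C_0\delta$.

Normalize the tangent vector at $\sigma$ of the curve $s\mapsto(\cH(U^0,s),s)$, in the coordinates $(z,S,s)$, as
$$
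\dot X=(r^++Kr^-,\ \dot S,\ \dot\sigma),\qquad\dot S\ne0.
$$
Set
$$
g(t)=a\big(t-\Phi(t)/\lambda^+\big),\qquad\phi(t)=\Phi(t)+\dot\sigma\,\chi_2(t)\int_0^tg,
$$
where $\chi_2$ is a fixed smooth cutoff which equals $1$ on an interval $[0,R']$ containing the support of $g$ and vanishes for large $t$. Then
\begin{equation}\label{phi}
\|\phi-\Phi\|_{C^1}+\|\phi'-\Phi'-\dot\sigma g\|_{C^1}\le C\delta^2,\qquad|\phi''|\le C\delta.
\end{equation}
Define the entropy profile $S^{\rm b}$ by $S^{\rm b}(\phi(t))=\dot Sg(t)$, so that $TV(S^{\rm b})=|\dot S|\,TV(a)$.

We call $(a,b,\phi'-\sigma,S^{\rm b})$ a block, and superpose $P$ dilated copies of it, where $P\delta\le1$. Thus the shock speed and the entropy behind the shock are prescribed as
$$
\sigma+\sum_{k=0}^{P-1}(\phi'-\sigma)(\varrho^kt),\qquad S(m)=S^*+\sum_{k=0}^{P-1}S^{\rm b}(\varrho^km).
$$
The ratio $\varrho$ is large and independent of $\delta$. The supports of the copies are then disjoint, and
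\begin{equation}\label{Sbound}
|S-S^*|\le C\delta^2,\qquad\int|S'|\,dm\le CP\delta\le C.
\end{equation}
Note that the shock returns to the line $m=\sigma t$ after each block.

The constant $z^*$ solves \eqref{smooth} for any profile $S(m)$. In Steps 2--4, we construct the perturbations of $z^*$ and $U^0$ due to one block, rescaled to unit size. Of the other blocks, we use only \eqref{Sbound}, which is invariant under dilations. These perturbations will be supported in a fixed annulus $\{1/C\le t+m\le C\}$. For large $\varrho$, the annuli of different blocks are disjoint, and the pieces form a single solution.

\smallskip
\emph{Step 2 (The flow behind the shock).} We solve, with $m$ as the evolution variable and $t\in\R$,
\begin{equation}\label{side}
z_m+\mathcal Bz_t=0,\quad\mathcal B=JA(z,S(m)),\qquad z|_{m=0}=z^*+a(t)r^++b(t)r^-.
\end{equation}
The contact conditions hold exactly, since $a=\sO b$. The system is strictly hyperbolic, with eigenvalues close to $\pm1/\lambda^\pm$. Let $l_i(z,S)$ be its left eigenvectors. As long as $|z_t|\le1$ and $z$ is close to $z^*$, we have along the $i$th characteristic
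$$
\Big|\frac{d}{dm}\big(l_i\cdot\partial_t^k(z-z^*)\big)\Big|\le C(1+|S'|)\,|\partial_t^k(z-z^*)|+\begin{cases}0,&k=0,1,\\C|z_t|^3,&k=2.\end{cases}
$$
By \eqref{l1}, \eqref{Sbound}, and the Gronwall inequality, the smooth solution exists on any fixed bounded interval of $m$ when $\delta$ is small, and
\begin{equation}\label{zest}
|\partial_t^k(z-z^*)|\le C\delta^{2-k},\qquad k=0,1,2.
\end{equation}
Fix $\sigma'\in(\sigma,\lambda^+)$. By finite propagation speed, the support of $z-z^*$ meets the sector $\{0\le m\le\sigma't\}$ only inside a fixed annulus. This sector contains the region behind the shock.

Let $\mathcal B^*=JA(z^*,S^*)$. The difference $\tilde e=z-z^{\rm lin}$, with $z^{\rm lin}$ as in \eqref{zlin}, solves
$$
\tilde e_m+\mathcal B^*\tilde e_t=(\mathcal B^*-\mathcal B)z_t,\qquad\tilde e|_{m=0}=0.
$$
By \eqref{Sbound} and \eqref{zest}, the right-hand side is $O(\delta^3)$ and its $t$-derivative is $O(\delta^2)$. Integrating along the constant characteristics, and using the equation for $\tilde e_m$, we obtain
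\begin{equation}\label{err}
\|z-z^{\rm lin}\|_{C^1}\le C\delta^2.
\end{equation}

\smallskip
\emph{Step 3 (The state ahead of the shock).} Put $X(t)=\big(z(t,\phi(t)),S(\phi(t)),\phi'(t)\big)$ and $X^*=(z^*,S^*,\sigma)$. By the definition of $\Phi$,
$$
z^{\rm lin}(t,\Phi(t))=z^*+g(t)(r^++Kr^-)+\mathsf d(t)r^-,\qquad\mathsf d(t)=(b\circ T-Ka)\big(t-\Phi(t)/\lambda^+\big).
$$
Since $\|z^{\rm lin}-z^*\|_{C^2}\le C$, the estimates \eqref{phi} and \eqref{err} give
\begin{equation}\label{X}
X-X^*=g\dot X+\big(\mathsf d\,r^-,\ 0,\ \Phi'-\sigma\big)+O(\delta^2)\qquad\text{in }C^1.
\end{equation}

The speed $\sigma$ is not characteristic for $U^0$. By the implicit function theorem, the Rankine-Hugoniot conditions determine the state ahead of the shock as a smooth function $\mathcal R(X)$ near $X^*$. This function is identically $U^0$ along the shock curve of $U^0$, so that $D\mathcal R(X^*)\dot X=0$.

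Set $\hat V(t)=\mathcal R(X(t))$. Since $\|X-X^*\|_{C^1}\le C\delta$, we have $\hat V'=D\mathcal R(X^*)X'+O(\delta^2)$, and the first term on the right of \eqref{X} drops out. By \eqref{l2},
\begin{equation}\label{Vhat}
\|\hat V-U^0\|_{C^1}\le C\delta,\qquad TV(\hat V)\le C_0\delta+C\delta^2.
\end{equation}

\smallskip
\emph{Step 4 (The incoming flow).} Write \eqref{smooth} as $V_t+\mathcal A(V)V_m=0$, and solve it with the data $V=\hat V$ on $m=\phi(t)$. All the characteristic speeds near $U^0$ are less than $\ls<\phi'$. With $n=m-\phi(t)$ as the evolution variable, we thus have the strictly hyperbolic Cauchy problem
$$
V_n+\big(\mathcal A(V)-\phi'(t)\big)^{-1}V_t=0,\qquad V|_{n=0}=\hat V.
$$
By \eqref{phi}, \eqref{Vhat}, and the same estimates along characteristics as in Step 2, it has a smooth solution with $\|V-U^0\|_{C^1}\le C\delta$ on any fixed bounded interval of $n$, in both directions. By finite propagation speed, the support of $V-U^0$ meets the sector $\{0\le\ls t\le m\}$ only inside a fixed annulus.

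Let $\lambda_i$ and $l_i$ now denote the eigenvalues and left eigenvectors of $\mathcal A(V)$. In the variables $(t,m)$, the components $\nu_i=l_i\cdot V_m$ satisfy $\partial_t\nu_i+\partial_m(\lambda_i\nu_i)=O(|V_m|^2)$. On the shock, $(\phi'-\lambda_i)\nu_i=l_i\cdot\hat V'$. Integrating the equation for $|\nu_i|$ over $\{t>0,\ m>\phi(t)\}$, we find
$$
\int_0^\infty|\nu_i(0,m)|\,dm\le\int_0^\infty|l_i\cdot\hat V'|\,dt+C\delta^2.
$$
Hence, for small $\delta$, one block contributes at most $C_1\delta$ to $\sum_jTV(V_j(0,\cdot))$, where $C_1\ge1$ depends only on the pattern.

\smallskip
\emph{Step 5 (Choice of the parameters).} We have obtained an $O(\delta)$-perturbation with
$$
\sum_jTV\big(V_j(0,\cdot)\big)\le C_1P\delta,\qquad\sum_jTV(S_j)\ge c_1LP\delta,\qquad c_1=\min_j|\dot S_j|.
$$
Choose $L>2C_1N^2/c_1$, then $\delta$ small, and $P=\lfloor1/(C_1N\delta)\rfloor$. The first sum is at most $1/N$, and the second is at least $N$. A final dilation places all the annuli in $\{t+m<r\}$. For $t\ge r$, the whole nonconstant part of the profiles $S_j$ lies behind the shocks.
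\end{proof}

Returning to the Eulerian coordinates, we obtain

\begin{theorem}\label{inflation}
Consider a two-shock pattern of \eqref{uns} or \eqref{ste} with $\cI>1$. For any $N>1$ and $r>0$, there is a smooth perturbation of its Riemann data, compactly supported in $\{0<|y|<r\}$ and of total variation at most $1/N$, with the following property. The perturbed problem has a global entropy solution $\bar U$, which is smooth except on two shocks and one contact discontinuity, and
$$
TV\big(S(\bar U(t,\cdot))\big)\ge N\qquad\text{for all }t\ge r.
$$
\end{theorem}

\section{Relative entropy and uniqueness}

We now show that no other solution can avoid this growth. For two states with the same $B$, define
\begin{align*}
\eta(U|\tilde U)&=E-\tilde E+\tilde p(\tau-\tilde\tau)-\tilde w(v-\tilde v)-\tilde\Theta(S-\tilde S),\\
Q(U|\tilde U)&=(p-\tilde p)(w-\tilde w).
\end{align*}
By \eqref{gibbs}, with $\Delta=U-\tilde U$,
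\begin{equation}\label{taylor}
\eta=\tfrac12\Delta z\cdot\tilde A\Delta z+\tfrac12\tilde G_{SS}(\Delta S)^2+O(|\Delta|^3),\qquad Q=\tfrac12\Delta z\cdot J\Delta z.
\end{equation}

\begin{lemma}\label{pos}
On each compact subset of $\cO$, $\eta(U|\tilde U)$ is comparable to $|U-\tilde U|^2$.
\end{lemma}

\begin{proof}
By \eqref{taylor}, it suffices to show that $\eta>0$ for $U\ne\tilde U$. Put $x=\tilde u/u$, $Y=\theta/\tilde\theta$, and $\mathsf M=\tilde u^2/\tilde c^2$. Using $B=\tilde B$ in the case of \eqref{ste}, we compute
$$
\frac{\tilde u}{\tilde\theta}\,\eta=\frac{(v-\tilde v)^2}{2\tilde\theta}+\Big(\frac\tau{\tilde\tau}-1-\ln\frac\tau{\tilde\tau}\Big)+\Gamma(x,Y),
$$
where
$$
\Gamma=\frac{\gamma\mathsf M}2\Big(1-\frac1x\Big)^2+\ln x+Y(1-x)+\frac{Y-1-\ln Y}{\gamma-1}.
$$
If $x=1$, which covers \eqref{uns}, then $\Gamma\ge0$, with equality only for $Y=1$.

For \eqref{ste}, the states lie in $\cO$ exactly when $\mathsf M>1$ and $Yx^2<\mathsf M$. We have the identity
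$$
x\Gamma_x+(\gamma-1)Y\Gamma_Y=\gamma(x-1)\big(\mathsf Mx^{-2}-Y\big).
$$
If $x>1$, decrease $x$ to $1$ along the curve $Yx^{1-\gamma}={\rm const}$. The inequality $Yx^2<\mathsf M$ persists and $\Gamma$ strictly decreases, so $\Gamma>0$ at the starting point. If $x<1$, the minimum of $\Gamma(x,\cdot)$ is attained at $Y_*(x)=(1+(\gamma-1)(1-x))^{-1}<1$. There $\Gamma_Y=0$, and the identity gives $\frac d{dx}\Gamma(x,Y_*(x))<0$. Hence $\Gamma(x,Y)>\Gamma(1,1)=0$.
\end{proof}

\begin{lemma}\label{rel}
Let $U$ be an entropy solution of \eqref{lag}, and let $\tilde U$ take values in a compact subset of $\cO$. Suppose that, in the unreflected variables, $\tilde z$ is Lipschitz and $\tilde S$ is Lipschitz on each side of $m=0$. Then, in the sense of distributions up to $t=0$,
\begin{equation}\label{relineq}
\eta_t+Q_m\le C|\tilde z_t|\,\eta+C\big(|\tilde A\tilde z_t+J\tilde z_m|+|\tilde S_t|\big)\sqrt\eta.
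\end{equation}
\end{lemma}

\begin{proof}
Multiply the four relations in \eqref{lag} by $\tilde p$, $-\tilde w$, $1$, and $-\tilde\Theta$. The jump of $\tilde\Theta$ at $m=0$ is harmless, since the entropy inequality contains no $m$-derivative. By \eqref{gibbs},
$$
\eta_t+Q_m\le\Delta\tau\,\tilde p_t-\Delta v\,\tilde w_t-\Delta S\,\tilde\Theta_t-\Delta z\cdot J\tilde z_m.
$$
Now $(\Delta\tau,-\Delta v)=-\tilde A\Delta z+\tilde G_{zS}\Delta S+O(|\Delta|^2)$ and $\tilde\Theta_t=\tilde G_{zS}\cdot\tilde z_t+\tilde G_{SS}\tilde S_t$. The right-hand side is therefore
$$
-\Delta z\cdot(\tilde A\tilde z_t+J\tilde z_m)-\tilde G_{SS}\,\Delta S\,\tilde S_t+O(|\tilde z_t||\Delta|^2),
$$
and Lemma \ref{pos} applies.
\end{proof}

From now on, the pattern is one of those in the definition of $\cP$. The next lemma is the only place where the restriction on the upstream Mach numbers is used. We again drop the index $j$.

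\begin{lemma}\label{flux}
There exist $\ls\in(\lambda^+(U^0),\sigma)$ and $\varepsilon_0>0$ with the following property. Let $|V-U^0|\le\varepsilon_0$, $|\hat s-\sigma|\le\varepsilon_0$, and $\hat U=\cH(V,\hat s)$. Suppose that either $U=\cH(V,s)\in\cO$ with $\ls\le s\le\hat\lambda$, or $U=V$ and $s=\ls$. Then
$$
Q(U|\hat U)-s\,\eta(U|\hat U)\ge c_0|s-\hat s|^2,
$$
where $c_0>0$ depends only on the pattern and on $\hat\lambda$.
\end{lemma}

\begin{proof}
Put $\xi=1/s$ and $\hat\xi=1/\hat s$. The Rankine-Hugoniot conditions give
$$
\xi Q(U|\hat U)-\eta(U|\hat U)=\xi Q(V|\hat U)-\eta(V|\hat U)+\hat\Theta\big(S(U)-S(V)\big).
$$
For $U=\cH(V,s)$, the left-hand side is $O(|\xi-\hat\xi|^2)$, and the right-hand side is $\hat\Theta\Sigma(\xi)$ plus an affine function of $\xi$. This identifies the affine function. In both cases, we obtain
\begin{equation}\label{tangent}
\xi Q(U|\hat U)-\eta(U|\hat U)=\hat\Theta\big(S(U)-S(V)-\Sigma(\hat\xi)-\Sigma'(\hat\xi)(\xi-\hat\xi)\big).
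\end{equation}

In the first case, $S(U)-S(V)=\Sigma(\xi)$ with $\xi\in I(V)$. By Lemma \ref{shock}(iii), $\Sigma$ is convex on $I(V)$, and $\Sigma''$ has a positive lower bound near $1/\sigma$, uniformly for $V$ near $U^0$. The claim follows.

In the second case, $S(U)-S(V)=0$. When $V=U^0$, $\hat s=\sigma$, and $\xi$ is replaced by $1/\lambda^+(U^0)$, where $\Sigma$ vanishes, the right-hand side of \eqref{tangent} is positive by strict convexity. It remains positive if $\ls$ is close to $\lambda^+(U^0)$ and $\varepsilon_0$ is small.
\end{proof}

We fix these $\ls_j$. By \eqref{taylor}, there is $\epsilon_1>0$ such that, for all $U$ and $\tilde U$ within $2\epsilon_1$ of $U_j^0$,
\begin{equation}\label{ball}
\lambda^+(U)<\ls_j,\qquad Q(U|\tilde U)\le\ls_j\,\eta(U|\tilde U).
\end{equation}
We decrease $\varepsilon_0$ so that $\varepsilon_0\le\epsilon_1$.

\begin{theorem}\label{unique}
For each compact set $\cK\subset\cO$, there is $\hat\lambda$, depending only on $\cK$ and the pattern, such that the following holds. Let $\bar U$ be an $\varepsilon_0$-perturbation, and let $2\hat\lambda t_0<m_0$. Let $U$ be an entropy solution of \eqref{lag} in $(0,t_0)\times(-m_0,m_0)$ with values in $\cK$ and with the same data as $\bar U$. If $U(t,\cdot)\in BV_{loc}$ for a.e. $t$, then $U=\bar U$ a.e. in $\{|m|<m_0-\hat\lambda t\}$.
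\end{theorem}

\begin{proof}
Enlarge $\cK$ to contain the values of all $\varepsilon_0$-perturbations. By Lemma \ref{pos}, we can choose $\hat\lambda>\max_j\sigma_j+\varepsilon_0$ so that $|Q|\le\hat\lambda\eta$ for pairs of states in $\cK$. The constants $C$ below may depend on $\bar U$ and $t_0$.

For a.e. $t$, the function $U(t,\cdot)$ has one-sided limits everywhere. Using cutoff functions and dominated convergence, we may therefore integrate \eqref{lag} and \eqref{relineq} over regions bounded by Lipschitz curves $m=h(t)$, with the traces $U_\pm(t)=U(t,h(t)\pm)$. In particular, $(U_-,U_+,h')$ satisfies the Rankine-Hugoniot and entropy conditions for a.e. $t$.

\smallskip
\emph{Step 1 (The shifted fronts).} We follow the construction in \cite{LV}, on each side separately. Take a continuous function $\mathcal V:\cO\to[\ls,\hat\lambda]$ which equals $\ls$ for $|U-U^0|\le\epsilon_1$ and $\hat\lambda$ for $|U-U^0|\ge2\epsilon_1$. Solve
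$$
h_n'(t)=n\int_0^{1/n}\mathcal V\big(U(t,h_n(t)+m)\big)\,dm,\qquad h_n(0)=0,
$$
and let $h$ be the uniform limit of a subsequence. For a.e. $t$, all the limit points of $h_n'(t)$ lie between $\mathcal V(U_-(t))$ and $\mathcal V(U_+(t))$. Hence so does $h'(t)$.

\smallskip
\emph{Step 2 (The flow ahead of the shifted fronts).} We claim that, for a.e. $t$,
\begin{equation}\label{out}
Q(U_+|V)-h'\eta(U_+|V)\le0,\qquad V=V(t,h(t)).
\end{equation}
If $|U_+-U^0|\le2\epsilon_1$, this follows from \eqref{ball}. Otherwise, we must also have $|U_--U^0|>2\epsilon_1$. Indeed, if not, then $(U_-,U_+)$ is an admissible shock of speed $h'\ge\ls>\lambda^+(U_-)$, contrary to \eqref{lax}. Hence $h'=\hat\lambda$, and \eqref{out} holds again.

Integrate \eqref{relineq}, with $\tilde U=V$, over $\{h(t)<m<m_0-\hat\lambda t\}$. Both lateral terms have the favorable sign, so the Gronwall inequality gives $U=V$ in this region. Consequently, $U_+=V(t,h(t))$ for a.e. $t$, and either $U_-=\cH(U_+,h')$, or $U_-=U_+$ and $h'=\ls$.

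\smallskip
\emph{Step 3 (The flow between the shifted fronts).} On each side, set
$$
\tilde U(t,m)=\bar U\big(t,\kappa(t)m\big),\qquad\kappa=\phi/h,\qquad0\le m\le h(t).
$$
Then $\tilde U$ satisfies \eqref{contact}. Since $\ls t\le h\le\hat\lambda t$,
$$
|\kappa-1|+|m\kappa'|\le C\big(|h'-\phi'|+|h-\phi|/t\big).
$$
The solution $\bar U$ behind the shock is constant near the origin, so $|\nabla\bar U|\le Ct$ there for $t\le t_0$. It follows that $|\tilde z_t|\le C$ and
\begin{equation}\label{res}
|\tilde A\tilde z_t+J\tilde z_m|+|\tilde S_t|\le C\big(|h'-\phi'|+|h-\phi|\big).
\end{equation}

On the curve $m=h(t)$, we have $\tilde U=\cH(V(t,\phi),\phi')$. Compare it with $\hat U=\cH(V(t,h),\phi')$. Then
$$
|\tilde U-\hat U|\le C|h-\phi|,\qquad|U_--\hat U|\le C|h'-\phi'|.
$$
The second bound follows from the smoothness of $\cH$ when $h'$ is near $\sigma$, and from the boundedness of $\cK$ otherwise. The derivatives of $Q$ and $\eta$ in their second argument vanish on the diagonal. Lemma \ref{flux} and the Young inequality thus give
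\begin{equation}\label{diss}
Q(U_-|\tilde U)-h'\eta(U_-|\tilde U)\ge\frac{c_0}2|h'-\phi'|^2-C|h-\phi|^2.
\end{equation}

Let $\mathcal E(t)=\sum_j\int_0^{h_j(t)}\eta(U|\tilde U)\,dm$. Integrate \eqref{relineq} over the region between the two shifted fronts. By \eqref{res}, \eqref{diss}, and the Young inequality, for a.e. $t$,
$$
\mathcal E(t)+\frac{c_0}4\sum_j\int_0^t|h_j'-\phi_j'|^2\le C\int_0^t\Big(\mathcal E+\sum_j|h_j-\phi_j|^2\Big).
$$
Since $|h_j-\phi_j|^2(t)\le t\int_0^t|h_j'-\phi_j'|^2$, the Gronwall inequality yields $h_j=\phi_j$ and $\mathcal E=0$. Together with Step 2, this proves the theorem.
\end{proof}

\begin{remark}\label{rCR}
Carry out the construction of Section 4 with these $\ls_j$ and with $\varepsilon=\varepsilon_0$. For a pattern in $\cP$, the solution in Theorem \ref{inflation} is then the only entropy solution in $(0,T)\times\R$ which is locally of bounded variation in $y$ for a.e. $t$. Hence no approximation scheme converging to an entropy solution can obey a uniform $BV$ bound for all small $BV$ perturbations of these Riemann data. By Lemma \ref{patterns}, this applies for every $\gamma>1$ to some of the steady configurations considered in \cite{CR}.
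\end{remark}

\section{Nonexistence of entropy solutions in $BV$}

Let $\mathbb X$ be the Banach space of right-continuous $BV$ functions on $\R$, with the norm $\sup|U|+TV(U)$. Let $\mathbb X^\infty=\mathbb X\cap C^\infty(\R\setminus\{0\})$, with the Fr\'echet topology given by this norm and the $C^k$ seminorms on compact subsets of $\R\setminus\{0\}$. By Lemma \ref{patterns}, the set
$$
\mathbb D=\big\{U_0\in\mathbb X:\ \overline{U_0(\R)}\subset\cO,\ \ (U_0(0-),U_0(0+))\in\cP\big\}
$$
is open. It is nonempty for \eqref{ste} with any $\gamma>1$, and for \eqref{uns} with $1<\gamma<\gamma_*$.

\begin{theorem}\label{main}
Let $\psi$ be a positive continuous function on $(0,\infty)$. There is a dense $G_\delta$ subset of $\mathbb D$ such that, for any $U_0$ in this subset and any $T,\ell>0$, every entropy solution in $(0,T)\times(-\ell,\ell)$ with data $U_0$ satisfies
\begin{equation}\label{infty}
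\int_0^T\psi(t)\,TV\big(U(t,\cdot);(-\ell,\ell)\big)\,dt=\infty.
\end{equation}
The same holds with $\mathbb D\cap\mathbb X^\infty$, in the topology of $\mathbb X^\infty$, in place of $\mathbb D$.
\end{theorem}

\begin{proof}
Let $\cK_n$ be an increasing sequence of compact sets whose interiors cover $\cO$. Denote by $\mathcal F_n$ the set of $U_0\in\mathbb D$ which admit an entropy solution with values in $\cK_n$, for $T=\ell=1/n$, such that the integral in \eqref{infty} is at most $n$. If $U_0$ has any solution for which \eqref{infty} fails, then $U_0$ belongs to some $\mathcal F_n$. By the Baire theorem, it suffices to show that each $\mathcal F_n$ is closed in $\mathbb D$ and has empty interior.

\smallskip
\emph{Step 1 ($\mathcal F_n$ is closed).} First note that $W$ is injective on $\cO$. Indeed, if $W(U)=W(\tilde U)$, the two states have the same $\tau,v,E$, and the same $B$ in the case of \eqref{ste}. Then $\eta(U|\tilde U)=\tilde\Theta(\tilde S-S)$ and $\eta(\tilde U|U)=\Theta(S-\tilde S)$ cannot both be positive, so $U=\tilde U$ by Lemma \ref{pos}.

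Now take a convergent sequence of data in $\mathcal F_n$, with solutions $U^k$. By the integral bound and \eqref{sys}, the functions $W(U^k)$ are bounded in $BV$ on $\{t>\epsilon\}$ for each $\epsilon>0$. A subsequence converges a.e., and so does $U^k$, since $W$ is a homeomorphism of $\cK_n$ onto its image. The limit is an entropy solution with the limit data. It obeys the same integral bound by lower semicontinuity.

\smallskip
\emph{Step 2 ($\mathcal F_n$ has empty interior).} Let $U_0\in\mathbb D$. Take a smooth cutoff $\chi$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $0<r<1/n$, set
$$
U_0^r(y)=U_0(0\pm)+\big(1-\chi(y/r)\big)\big(U_0(y)-U_0(0\pm)\big),\qquad\pm y>0.
$$
The variation of $U_0$ on $(-2r,0)$ and on $(0,2r)$ tends to zero with $r$. Hence $U_0^r\to U_0$ in $\mathbb X$. On $(-r,r)$, the function $U_0^r$ is the Riemann datum of a pattern in $\cP$.

Fix $r$, and let $\hat\lambda$ be given by Theorem \ref{unique} for $\cK_n$. Choose $m_0>0$ and $t_0\in(0,1/n)$ with $2\hat\lambda t_0<m_0$, so small that, for every solution with values in $\cK_n$, the Lagrangian image of $(0,t_0)\times(-r,r)$ contains $(0,t_0)\times(-m_0,m_0)$. These numbers depend only on $r$, $n$, and the pattern.

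Apply Proposition \ref{construct} with $\varepsilon=\varepsilon_0$, a large $N$, and a radius $r'<\frac12\min(t_0,m_0)$. In the Eulerian coordinates, the data of the resulting solution $\bar U$ differ from the Riemann data by a smooth function $\varphi$ with $\|\varphi\|_{\mathbb X}\le C/N$. For small $r'$, this function is compactly supported in $\{0<|y|<r\}$.

Suppose that $U_0^r+\varphi\in\mathcal F_n$, with solution $U$. In the Lagrangian coordinates, $U$ and $\bar U$ have the same data on $(-m_0,m_0)$. By Theorem \ref{unique}, $U=\bar U$ for $|m|<m_0/2$ and $t<t_0$. Since $S$ is Lipschitz on $\cK_n$, there is $c_n>0$ such that
$$
n\ge\int_{t_0/2}^{t_0}\psi(t)\,TV\big(U(t,\cdot);(-r,r)\big)\,dt\ge c_nN\int_{t_0/2}^{t_0}\psi(t)\,dt.
$$
This is false for large $N$. Thus $U_0$ is a limit of data outside $\mathcal F_n$.

If $U_0\in\mathbb X^\infty$, then $U_0^r+\varphi\in\mathbb X^\infty$, and it equals $U_0$ for $|y|\ge2r$. The approximation therefore holds in $\mathbb X^\infty$ as well, which proves the last assertion.
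\end{proof}

Taking $\psi=1$ and using Lemma \ref{patterns}, we conclude

\begin{corollary}\label{final}
Consider either \eqref{ste} with any $\gamma>1$, or \eqref{uns} with $1<\gamma<\gamma_*$. There exist $BV$ data, with values in a compact subset of $\cO$ and smooth except for one jump at $y=0$, such that the Riemann problem at this jump is solvable within $\cO$, but there is no entropy solution of bounded variation in any rectangle $(0,T)\times(-\ell,\ell)$. For \eqref{ste}, the total variation of the data can be arbitrarily small.
\end{corollary}

\begin{remark}
The last assertion does not conflict with Glimm's theorem, whose smallness threshold depends on the distance of the data from the sonic states. The choice $\psi(t)=t$ in Theorem \ref{main} also excludes solutions whose total variation is $O(1/t)$.
\end{remark}

\begin{remark}
Theorem \ref{main} does not exclude solutions of unbounded variation, or solutions which leave every compact subset of $\cO$, such as steady flows with subsonic regions. We have not treated the borderline case $\cI=1$. For steady patterns with $\cI>1$ and an upstream Mach number at least $\sqrt2$, we have proved the growth in Theorem \ref{inflation}, but not the uniqueness or the nonexistence.
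\end{remark}

\end{document}
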